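# Tight Approximation for Log-Determinant Maximization

Claude

*Autonomous unpublished manuscript*

## Abstract

In log-determinant maximization, we are given a positive semidefinite matrix $K$ and must choose $k$ indices $S$ that maximize $\ln\det(I+K_S)$. This is the information-gain objective of sensor placement and Bayesian experimental design. The greedy algorithm achieves a $(1-1/e)$-approximation, while the known hardness result only rules out ratios extremely close to $1$. What is the best ratio achievable in polynomial time?

We show that the answer is $\gamma^\star\approx0.786$, a constant defined by the Marchenko–Pastur law. First, we give a randomized $(\gamma^\star-\varepsilon)$-approximation algorithm, which maximizes a Poisson-smoothed concave surrogate and rounds it without losing surrogate value. Second, we prove that no $(\gamma^\star+\varepsilon)$-approximation exists unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The same reduction shows that the base $e$ in Nikolov's $e^{k+o(k)}$-approximation for the maximum subdeterminant problem is optimal. It also gives tight bounds for the largest simplex problem and for $D$-optimal design with as many experiments as dimensions.

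## 1 Introduction

In *log-determinant maximization*, the input is a positive semidefinite matrix $K\in\mathbb Q^{n\times n}$ and an integer $k$. The task is to select $S\subseteq[n]$ with $|S|=k$ that maximizes

$$f(S):=\ln\det(I+K_S),$$

where $K_S$ is the principal submatrix indexed by $S$. Suppose that a Gaussian vector with covariance $K$ is observed on the coordinates $S$ under unit noise. Then $f(S)/2$ is the information gained about the vector, which makes $f$ a standard objective for sensor placement and experimental design (Srinivas et al., 2010). Maximizing $f$ is also the problem of finding the most likely $k$-set of a determinantal point process whose kernel has all eigenvalues at least $1$ (Kulesza and Taskar, 2012).

The function $f$ is monotone and submodular, so the greedy algorithm achieves a $(1-1/e)$-approximation (Nemhauser et al., 1978). To our knowledge, no better ratio is known for general $K$. In the other direction, Ohsaka (2022) proved that the problem is NP-hard to approximate within a factor of $1+10^{-10^{13}}$. We close this gap.

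### Measuring the Loss

Suppose that the optimal solution consists of $k$ orthogonal vectors in $\mathbb R^k$, each of squared length $\lambda$, so that its value is $k\ln(1+\lambda)$. By comparison, $k$ random vectors of the same length have value about $k\varphi(\lambda)$, where

$$\varphi(\lambda):=\min_{b>0}\big\{\ln(1+b\lambda)+b-1-\ln b\big\}.\tag{1}$$

This is the mean of $\ln(1+\lambda z)$ when $z$ follows the Marchenko–Pastur law of a square random matrix (Verdú and Shamai, 1999). Our proofs use only formula (1). The worst ratio between the two values is

$$\gamma^\star:=\min_{\lambda>0}\frac{\varphi(\lambda)}{\ln(1+\lambda)}\approx0.786 .$$

Informally, our results say that an efficient algorithm can always do as well as random vectors, and in the worst case cannot do better.

### Our Contributions

| Problem | Known algorithm | Known hardness | This paper |
|---|---|---|---|
| Log-determinant | $1-1/e\approx0.632$ | no PTAS | **algorithm $\gamma^\star-\varepsilon$, hardness $\gamma^\star+\varepsilon$** |
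| Maximum $k\times k$ subdeterminant | $e^{k+o(k)}$ | $c^k$ for some $c>1$ | **hardness $(e-\varepsilon)^k$** |
| Largest simplex in $\mathbb R^k$ | $e^{k/2+o(k)}$ | $c^k$ for some $c>1$ | **hardness $(\sqrt e-\varepsilon)^k$** |
| $D$-optimal design, $k$ vectors in $\mathbb R^k$ | $e$ | no PTAS | **hardness $e-\varepsilon$** |

*Table 1: Known and new results, the latter in bold. Here $\varepsilon>0$ is arbitrary. The known hardness results assume $\mathrm P\ne\mathrm{NP}$, while ours assume $\mathrm{NP}\not\subseteq\mathrm{BPP}$.*

**Rounding-Based Algorithm.** In Section 3.1, we maximize a concave surrogate $\Psi$ over fractional solutions. We round the result by drawing a set from a determinantal point process and adding further elements independently. The expected value of this set is at least the surrogate value. The constant $\gamma^\star$ enters only once, when we evaluate $\Psi$ at an optimal integral solution.

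**Matching Hardness.** In Section 3.2, we encode a Label Cover instance in the signs of a sparse orthogonal matrix. A consistent labeling flips entire columns, which preserves orthogonality. Any selection from an unsatisfiable instance flips the entries of a column in many independent groups, and then does no better than a random matrix.

**Volume Maximization.** In Section 3.3, we let the lengths of the vectors grow. This gives the last three rows of Table 1.

### Related Work

Our algorithm is built on an idea of Peters, Vaish, and Yadav (2026) from committee elections. They replace the harmonic utilities of Proportional Approval Voting by a Poisson-smoothed concave function, optimize that function, and observe that rounding preserves its value. Their guarantees then follow from scalar inequalities between the smoothed and the original utilities. Their work builds on the Poisson bounds of Dudycz et al. (2020) and Barman et al. (2021).

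A literal transfer of this idea fails for determinants. If there are many parallel copies of each of $k$ long orthogonal vectors, then independent sampling misses a $1/e$ fraction of the directions, and the ratio is again $1-1/e$. We therefore take the Poisson expectation inside the logarithm, and we add multipliers that keep the selection probabilities fixed.

For log-determinants, Sviridenko et al. (2017) improve on greedy under a bounded-curvature assumption, and Li and Xie (2024) obtain additive guarantees. Our rounding distribution is of the kind that Dereziński et al. (2020) call a regularized determinantal point process. Its analysis uses subadditivity of entropy in the manner of Anari et al. (2018).

For volume maximization, the algorithms in Table 1 are due to Nikolov (2015); see also Singh and Xie (2020). Exponential hardness with a small base was shown by Koutis (2006), Çivril and Magdon-Ismail (2013), and Di Summa et al. (2015). The reduction of Çivril and Magdon-Ismail also combines Label Cover with Hadamard matrices. Our random signs recall the estimator of Godsil and Gutman (1981). The proof of Lemma 3.6 is an interpolation argument in the style of Guerra (2003).

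## 2 Preliminaries

Let $[n]:=\{1,\dots,n\}$. All logarithms are natural.

**Problem instance.** We assume $1\le k\le n$ and $K\ne0$, and write $\mathrm{OPT}$ for the optimal value. For the analysis, we fix vectors $a_1,\dots,a_n$ with $K_{ij}=\langle a_i,a_j\rangle$. For $y\in\mathbb R^n_{\ge0}$, write $Y:=\operatorname{diag}(y)$. Then

$$\det(I+YK)=\det\Big(I+\sum_i y_ia_ia_i^{\top}\Big)=\sum_{J\subseteq[n]}\det(K_J)\prod_{i\in J}y_i,\tag{2}$$

where $\det K_\emptyset=1$.

**Determinantal point processes.** Let $\mathrm{DPP}(y)$ be the distribution on sets $J$ whose probabilities are proportional to the terms of the sum in (2). Let $p_i(y):=\Pr[i\in J]$. This distribution can be sampled, and $p(y)$ computed, in polynomial time. The events $i\in J$ are pairwise non-positively correlated (Kulesza and Taskar, 2012).

**The function $\varphi$ and the constant $\gamma^\star$.** The following facts are proved in Appendix A.

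**Lemma 2.1.** *For $\lambda>0$, the minimum in (1) is attained at the root $b\in(0,1)$ of $\lambda b^2+b=1$. We have $\varphi(\lambda)-\ln\lambda\to-1$ as $\lambda\to\infty$. The minimum defining $\gamma^\star$ is attained, and $0.786<\gamma^\star<0.7863$.*

**The surrogate.** For $x\in[0,1]^n$ and $b\in\mathbb R^n_{>0}$, define

$$G(x,b):=\ln\det\Big(I+\sum_ix_ib_i\,a_ia_i^{\top}\Big)+\sum_ix_i(b_i-1-\ln b_i),\qquad \Psi(x):=\inf_bG(x,b).$$

For fixed $b$, the function $G$ is nonnegative and concave in $x$. Hence $\Psi$ is nonnegative and concave as well.

The surrogate is a Poisson smoothing of the objective. If the $N_i$ are independent Poisson variables with means $x_i$, then (2) gives

$$G(x,b)=\ln\mathbb E\Big[\det\Big(I+\sum_iN_ia_ia_i^{\top}\Big)\prod_ib_i^{\,N_i-x_i}\Big].$$

**Matrix inequalities.** Let $s_1(M)\ge s_2(M)\ge\cdots$ denote the singular values of $M$. Let $\|M\|$ and $\|M\|_F$ be the operator and Frobenius norms. We use three standard facts; for the last two, see Horn and Johnson (2013).

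- *Fiedler (1971).* If $P$ and $Q$ are positive semidefinite, then $\det(P+Q)\ge\prod_i(s_i(P)+s_i(Q))$.
- *Weyl.* If $M-M'$ has rank at most $\rho$, then $s_{i+\rho}(M)\le s_i(M')$ for all $i$.
- *Mirsky.* $\sum_i(s_i(M)-s_i(M'))^2\le\|M-M'\|_F^2$.

**Label Cover.** An instance consists of a simple bipartite graph $(V,U,E)$, a label set for each vertex, and for each edge $vu$ a map $\pi_{vu}$ from the labels of $v$ to the labels of $u$. A labeling *satisfies* $vu$ if $\pi_{vu}$ sends the label of $v$ to the label of $u$. Appendix A derives the following form of the standard hardness result.

**Proposition 2.2.** *There is a constant $\kappa>0$ such that the following holds for every $t\ge1$. Consider instances in which each $v\in V$ has degree $r=2^t$ and at most $9^t$ labels, and each $u\in U$ has degree $D=8^t$. It is NP-hard to distinguish between the following cases:*

- *(Yes) some labeling satisfies all edges;*
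- *(No) every labeling satisfies at most $2^{-\kappa t}|E|$ edges.*

## 3 Results

We begin with the algorithm (Section 3.1). We then prove the matching hardness result (Section 3.2) and derive its consequences for volume maximization (Section 3.3).

### 3.1 Our Algorithm

> **Algorithm 1: Smooth and Sample**
>
> **Input:** $K$, $k$, and $\varepsilon\in(0,1/2)$. **Output:** a set of size $k$.
>
> 1. If $k<4/\varepsilon^2$, return an optimal set found by enumeration.
> 2. Approximately maximize $\Psi$ to obtain the vector $y$ of Lemma 3.3. Let $p:=p(y)$.
> 3. Draw $J\sim\mathrm{DPP}(y)$. Form $S$ from $J$ by adding each $i\notin J$ independently with probability $y_i/(1-p_i)$.
> 4. If $|S|>k$, return a uniformly random $k$-subset of $S$. Otherwise, return any $k$-set that contains $S$.

**Theorem 3.1** ($0.786$-approximation in polynomial time). *For every fixed $\varepsilon\in(0,1/2)$, Algorithm 1 runs in polynomial time and returns a set whose expected value is at least $(\gamma^\star-\varepsilon)\,\mathrm{OPT}$.*

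The proof has three parts. Lemma 3.2 bounds the surrogate at integral points. Lemma 3.3 computes a good fractional point. Lemma 3.4 shows that rounding preserves the surrogate value.

**Lemma 3.2** (Surrogate at integral points). *For every $O\subseteq[n]$, we have $\Psi(\mathbf 1_O)\ge\gamma^\star f(O)$.*

*Proof.* Let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of $K_O$. Fix $b$, and let $B:=\operatorname{diag}(b_i:i\in O)$. Then

$$G(\mathbf 1_O,b)=\ln\det(B^{-1}+K_O)+\sum_{i\in O}(b_i-1).$$

By Fiedler's inequality, after suitably renumbering the $b_i$, this is at least

$$\sum_i\big[\ln(b_i^{-1}+\lambda_i)+b_i-1\big]\ \ge\ \sum_i\varphi(\lambda_i)\ \ge\ \gamma^\star\sum_i\ln(1+\lambda_i)=\gamma^\star f(O).\qquad\square$$

In the next two lemmas, $y/x$ denotes coordinatewise division.

**Lemma 3.3** (Concave program). *In polynomial time, one can compute $y\in\mathbb Q^n_{>0}$ such that $x:=p(y)+y$ satisfies*

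$$x\in[0,1]^n,\qquad\sum_ix_i\le k,\qquad G(x,y/x)\ge(\gamma^\star-\varepsilon/2)\,\mathrm{OPT}.$$

With exact arithmetic, we would maximize $\Psi$ over the fractional solutions $x$, take the minimizing $b$, and set $y_i=x_ib_i$. The equation $x=p(y)+y$ is then the first-order condition for $b$, and the value bound follows from Lemma 3.2. Appendix B gives the proof with finite precision.

**Lemma 3.4** (Lossless rounding). *Let $y>0$, and suppose that $x:=p(y)+y$ lies in $[0,1]^n$. The set $S$ in Step 3 satisfies $\Pr[i\in S]=x_i$ for all $i$, $\operatorname{Var}|S|\le\sum_ix_i$, and*

$$\mathbb E[f(S)]\ge G(x,y/x).$$

*Proof.* Let $\theta_i:=y_i/(1-p_i)$, which lies in $(0,1]$ because $x_i\le1$. Then $\Pr[i\in S]=p_i+(1-p_i)\theta_i=x_i$. For $i\ne j$, the covariance of the events $i\in S$ and $j\in S$ is $(1-\theta_i)(1-\theta_j)$ times the covariance of $i\in J$ and $j\in J$. It is therefore non-positive, which gives the variance bound.

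Write $\mathrm H$ for Shannon entropy and $h$ for the binary entropy function. By (2), we have $f(S)=\ln\sum_{J'\subseteq S}\det K_{J'}$. Since $J\subseteq S$, Jensen's inequality for the conditional law of $J$ given $S$ yields

$$\mathbb E[f(S)]\ \ge\ \mathbb E[\ln\det K_J]+\mathrm H(J\mid S)\ =\ \mathbb E[\ln\det K_J]+\mathrm H(J)+\mathrm H(S\mid J)-\mathrm H(S).$$

We evaluate these terms using the definition of $\mathrm{DPP}(y)$, the independence of the additions, and subadditivity of entropy, respectively:

$$\mathbb E[\ln\det K_J]+\mathrm H(J)=\ln\det(I+YK)-\sum_ip_i\ln y_i,$$

$$\mathrm H(S\mid J)=\sum_i(1-p_i)h(\theta_i),\qquad \mathrm H(S)\le\sum_ih(x_i).$$

Since $x_i=p_i+y_i$, the total contribution of coordinate $i$ is

$$-p_i\ln y_i+(1-p_i)h(\theta_i)-h(x_i)=x_i\ln\frac{x_i}{y_i}+(1-p_i)\ln(1-p_i)\ \ge\ x_i\ln\frac{x_i}{y_i}-p_i.$$

Substituting $-p_i=y_i-x_i$, we obtain

$$\mathbb E[f(S)]\ge\ln\det(I+YK)+\sum_i\Big(x_i\ln\frac{x_i}{y_i}+y_i-x_i\Big)=G(x,y/x).\qquad\square$$

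*Proof of Theorem 3.1.* We may assume $k\ge4/\varepsilon^2$. By Lemmas 3.3 and 3.4, $\mathbb E[f(S)]\ge(\gamma^\star-\varepsilon/2)\mathrm{OPT}$. It remains to bound the loss in Step 4.

If $|S|\le k$, there is no loss, by monotonicity. If $|S|>k$, then by submodularity a random $k$-subset of $S$ has expected value at least $\frac k{|S|}f(S)$. In particular, $f(S)\le\frac{|S|}k\mathrm{OPT}$. The expected loss is therefore at most

$$\Big(1-\frac k{|S|}\Big)f(S)\le\frac{|S|-k}{k}\,\mathrm{OPT}.$$

Since $\mathbb E|S|\le k$ and $\operatorname{Var}|S|\le k$, we have $\mathbb E[\max(|S|-k,0)]\le\sqrt k$. Thus Step 4 loses at most $\mathrm{OPT}/\sqrt k\le(\varepsilon/2)\mathrm{OPT}$ in expectation. $\square$

### 3.2 Matching Hardness

For $\sigma>0$ and a $k\times k$ matrix $M$, write

$$\Phi_\sigma(M):=\ln\det(I+\sigma MM^{\top})=\sum_i\ln\big(1+\sigma s_i(M)^2\big).$$

Given a family of vectors, let $M_S$ be the matrix whose rows are the vectors indexed by $S$.

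**Theorem 3.5** (The ratio $\gamma^\star$ is optimal). *Fix $\sigma>0$ and $\varepsilon>0$. There is a randomized polynomial-time reduction from an NP-hard gap problem that outputs a family of rational unit vectors in $\mathbb R^k$ with the following properties.*

- *In the Yes case, the family always contains an orthonormal basis.*
- *In the No case, with probability at least $1-2^{-k}$, every $k$-set $S$ satisfies $\Phi_\sigma(M_S)\le k(\varphi(\sigma)+\varepsilon)$.*

*Consequently, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial-time algorithm approximates log-determinant maximization within a constant ratio larger than $\gamma^\star$.*

We first show that a matrix with independent, well-spread columns cannot beat the value $k\varphi(\sigma)$. The failure probability will be small enough for a union bound over all selections.

**Lemma 3.6** (Random columns). *Let $M$ be a $k\times k$ matrix with columns $z_m=C_m\xi_m$, where the $C_m$ are fixed matrices and the $\xi_m$ are independent uniform sign vectors. Let $\Sigma_m:=C_mC_m^{\top}$. Suppose that $\|\Sigma_m\|\le\eta$ for all $m$ and that $\sum_m\operatorname{tr}\Sigma_m\le k$. Then, for $0<\tau\le\sigma$,*

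$$\Pr\Big[\Phi_\sigma(M)>k\big(\varphi(\sigma)+\tau+\sigma^2\eta/2\big)\Big]\le\exp\Big(-\frac{\tau^2k}{8\sigma^2\eta}\Big).$$

*Proof.* Let $b\in(0,1)$ attain the minimum in (1) for $\lambda=\sigma$. We interpolate between a deterministic matrix and the random one by setting

$$T_m:=I+\sigma\sum_{l\le m}z_lz_l^{\top}+\sigma b\sum_{l>m}\Sigma_l\qquad(0\le m\le k).$$

Then $\ln\det T_k=\Phi_\sigma(M)$. By the AM–GM inequality, $\ln\det T_0\le k\ln(1+\sigma b)$.

Let $Z_m:=T_m-\sigma z_mz_m^{\top}$, so that $T_{m-1}=Z_m+\sigma b\Sigma_m$. Define $Q_m:=\sigma C_m^{\top}Z_m^{-1}C_m$. This matrix is positive semidefinite and depends only on $\xi_1,\dots,\xi_{m-1}$. Since $Z_m\succeq I$,

$$\|Q_m\|\le\sigma\eta,\qquad\operatorname{tr}Q_m^2\le\sigma^2\eta\operatorname{tr}\Sigma_m.\tag{3}$$

For $q\ge0$, we have $\ln(1+q)\le b-1-\ln b+bq$ and $\ln(1+bq)\ge bq-q^2/2$. Therefore,

$$\begin{aligned}\ln\det T_m-\ln\det T_{m-1}&=\ln(1+\xi_m^{\top}Q_m\xi_m)-\ln\det(I+bQ_m)\\&\le b-1-\ln b+b\Delta_m+\tfrac12\operatorname{tr}Q_m^2,\end{aligned}$$

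where $\Delta_m:=\xi_m^{\top}Q_m\xi_m-\operatorname{tr}Q_m$. Summing over $m$ and using (3), we get

$$\Phi_\sigma(M)\le k\big(\varphi(\sigma)+\sigma^2\eta/2\big)+b\sum_m\Delta_m.$$

It remains to bound $\Pr[\sum_m\Delta_m>\tau k]$. Let $\mu:=\tau/(4\sigma^2\eta)$, so that $\mu\|Q_m\|\le1/4$. Condition on $\xi_1,\dots,\xi_{m-1}$, and let $g$ be an independent standard Gaussian vector. The usual Gaussian linearization, together with $\cosh s\le e^{s^2/2}$, gives

$$\mathbb E\,e^{\mu\xi_m^{\top}Q_m\xi_m}=\mathbb E\,e^{\sqrt{2\mu}\,g^{\top}Q_m^{1/2}\xi_m}\le\mathbb E\,e^{\mu g^{\top}Q_mg}=\det(I-2\mu Q_m)^{-1/2}\le e^{\mu\operatorname{tr}Q_m+2\mu^2\operatorname{tr}Q_m^2}.$$

The last step uses $-\ln(1-s)\le s+s^2$ for $0\le s\le1/2$. Applying this bound for $m=k,\dots,1$ and using (3) yields $\mathbb E\exp(\mu\sum_m\Delta_m)\le\exp(2\mu^2\sigma^2\eta k)$. By Markov's inequality, the probability in question is at most

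$$\exp(-\mu\tau k+2\mu^2\sigma^2\eta k)=\exp\Big(-\frac{\tau^2k}{8\sigma^2\eta}\Big).\qquad\square$$

**The construction.** Take an instance from Proposition 2.2, where $t$ is a large constant to be chosen later. Let

$$k:=|E|=r|V|=D|U|.$$

The $k$ coordinates are the pairs $(u,i)\in U\times[D]$. Let $A$ and $A'$ be Hadamard matrices of orders $r$ and $D$, that is, $\pm1$ matrices with orthogonal rows. They exist because $r$ and $D$ are powers of two.

Number the edges at each $v\in V$ by $\alpha(vu)\in[r]$, and the edges at each $u\in U$ by $\beta(vu)\in[D]$. For every coordinate $(u,i)$ and every label $c$ of $u$, draw an independent uniform sign $\xi(u,i,c)$.

For each edge $vu$ and each label $c$ of $u$, let $d_{vu,c}$ be the unit vector supported on $\{u\}\times[D]$ with entries

$$d_{vu,c}(u,i):=\frac{A'_{\beta(vu),i}\;\xi(u,i,c)}{\sqrt D}.$$

The output family contains one vector for each $v\in V$, each $j\in[r]$, and each label $\ell$ of $v$:

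$$w_{v,j,\ell}:=\frac1{\sqrt r}\sum_{u:\,vu\in E}A_{j,\alpha(vu)}\;d_{vu,\pi_{vu}(\ell)}.$$

Each of these vectors has $rD$ nonzero entries, all equal to $\pm1/\sqrt{rD}=\pm4^{-t}$. Hence it is a rational unit vector. The family has at most $9^tk$ members.

**Lemma 3.7** (Completeness). *In the Yes case, the family contains an orthonormal basis.*

*Proof.* Let $(\ell_v)$ and $(c_u)$ form a labeling that satisfies every edge. For fixed $u$, the vectors $d_{vu,c_u}$ are the rows of $A'/\sqrt D$ with common column signs, so they are orthonormal. Different vertices $u$ use disjoint coordinates. Thus the $k$ vectors $d_{vu,c_u}$ form an orthonormal basis.

For each $v$, the vectors $w_{v,1,\ell_v},\dots,w_{v,r,\ell_v}$ arise by applying the orthogonal matrix $A/\sqrt r$ to the $r$ basis vectors that belong to the edges at $v$. The result is again an orthonormal basis. $\square$

For the No case, set $\eta:=2^{-\lfloor\kappa t/7\rfloor}$, so that $2^{-\kappa t}\le\eta^7$. The next lemma shows that every selection is close to a matrix covered by Lemma 3.6.

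**Lemma 3.8** (Soundness). *In the No case, for every $k$-set $S$ we can write $M_S=M_0+M_1+M_2$ such that:*

1. *$M_0$, as a function of the signs, satisfies the hypotheses of Lemma 3.6;*
2. *$\operatorname{rank}M_1\le2\eta k$ for every choice of signs;*
3. *$\|M_2\|_F^2\le\eta k$ for every choice of signs.*

*Proof.* We say that a row $(v,j,\ell)\in S$ casts one *vote* for the pair $(u,\pi_{vu}(\ell))$ at each neighbor $u$ of $v$. This vote accounts for the $D$ entries of the row in the columns $\{u\}\times[D]$, whose squares sum to $1/r$.

Call a pair $(u,c)$ *heavy* if it receives more than $\eta rD$ votes, and *light* otherwise. There are $kr=rD|U|$ votes, so at most $|U|/\eta$ pairs are heavy. This classification depends on $S$ but not on the signs.

*The light part.* Let $M_0$ contain the entries of all votes for light pairs. Its column $m=(u,i)$ has the form $\sum_c\xi(u,i,c)\,h_{m,c}$, where the vectors $h_{m,c}$ do not depend on the signs. For fixed $m$, they have disjoint supports, and $\|h_{m,c}\|^2\le\eta rD/(rD)=\eta$.

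Let $C_m$ be the matrix with columns $h_{m,c}$. Then $\|C_mC_m^{\top}\|\le\eta$, and

$$\sum_m\operatorname{tr}C_mC_m^{\top}=\|M_0\|_F^2\le\|M_S\|_F^2=k.$$

Different columns use different signs. This proves (1).

*The low-rank part.* Let $q:=\eta^{-2}$. Call $u$ *crowded* if more than $q$ pairs $(u,c)$ are heavy. Call $v$ *overloaded* if $S$ contains more than $q^2r$ rows of the form $(v,j,\ell)$. Let $M_1$ contain the entries of those votes for heavy pairs that are cast at a crowded $u$ or by a row of an overloaded $v$.

At most $|U|/(\eta q)=\eta|U|$ vertices are crowded, so they own at most $\eta k$ columns. Now delete these columns from $M_1$. The remaining nonzero rows belong to overloaded vertices, of which there are at most $k/(q^2r)$. The rows of one such $v$ lie in the span of the vectors $d_{vu,c}$ with $u$ not crowded and $(u,c)$ heavy. There are at most $rq$ of these vectors. Hence $\operatorname{rank}M_1\le\eta k+k/q\le2\eta k$, which proves (2).

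*The remainder.* Let $M_2$ contain the entries of the remaining votes, and let $N$ be the number of these votes. Then $\|M_2\|_F^2=N/r$. We use these votes to define a random labeling.

- For each $v$ that is not overloaded, list the labels of its rows in $S$, with one entry per row. Pad the list arbitrarily to length $q^2r$.
- For each $u$ that is not crowded, list the labels $c$ for which $(u,c)$ is heavy. Pad the list arbitrarily to length $q$.

Each of these vertices independently picks a uniformly random entry of its list. All other vertices receive arbitrary labels.

Each of the $N$ votes identifies an edge together with a pair of list positions that satisfies it. Different votes identify different such triples. Thus the expected number of satisfied edges is at least $N/(q^3r)$. By soundness, it is at most $\eta^7k$. Hence $\|M_2\|_F^2\le q^3\eta^7k=\eta k$, which proves (3). $\square$

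*Proof of Theorem 3.5.* The Yes case is Lemma 3.7. In the No case, fix $S$ and consider the decomposition from Lemma 3.8.

Let $\rho:=\lfloor2\eta k\rfloor$. Since $\sum_is_i(M_S)^2=k$, concavity shows that the $\rho$ largest singular values of $M_S$ contribute at most $2\eta k\ln(1+\frac\sigma{2\eta})$ to $\Phi_\sigma(M_S)$. By Weyl's inequality, the other singular values contribute at most $\Phi_\sigma(M_0+M_2)$.

The function $s\mapsto\ln(1+\sigma s^2)$ is $\sqrt\sigma$-Lipschitz. By Mirsky's inequality and Cauchy–Schwarz,

$$\Phi_\sigma(M_0+M_2)\le\Phi_\sigma(M_0)+\sqrt{\sigma k}\,\|M_2\|_F\le\Phi_\sigma(M_0)+k\sqrt{\sigma\eta}.$$

Now apply Lemma 3.6 to $M_0$ with $\tau:=\min(\varepsilon/2,\sigma)$. Except with probability $\exp(-\tau^2k/(8\sigma^2\eta))$, we have

$$\frac{\Phi_\sigma(M_S)}k\le\varphi(\sigma)+\frac\varepsilon2+\frac{\sigma^2\eta}2+\sqrt{\sigma\eta}+2\eta\ln\Big(1+\frac\sigma{2\eta}\Big).$$

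For large $t$, the last three terms sum to at most $\varepsilon/2$.

There are at most $\binom{9^tk}k\le(e\,9^t)^k$ sets $S$. The quantity $\ln(e\,9^t)$ grows linearly in $t$, whereas $1/\eta$ grows exponentially in $t$. Hence, for a sufficiently large constant $t$, the union bound gives a total failure probability of at most $2^{-k}$.

For the final claim, let $K$ be $\sigma$ times the Gram matrix of the family, where $\sigma$ is rational. Then $f(S)=\Phi_\sigma(M_S)$. The optimum is at least $k\ln(1+\sigma)$ in the Yes case. With high probability, it is at most $k(\varphi(\sigma)+\varepsilon)$ in the No case. By choosing $\sigma$ close to a minimizer in the definition of $\gamma^\star$ and choosing $\varepsilon$ small, we can make the ratio of these two values arbitrarily close to $\gamma^\star$. An algorithm with a better expected ratio, repeated a constant number of times, would distinguish the two cases with bounded error. $\square$

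### 3.3 Results for Volume Maximization

We consider three further problems.

- The *maximum subdeterminant* problem asks for a $k$-set $S$ that maximizes $\det L_S$, where $L$ is positive semidefinite.
- In *$D$-optimal design*, we choose $k$ of the given vectors $w_i\in\mathbb R^d$ to maximize $\det(\sum_{i\in S}w_iw_i^{\top})^{1/d}$.
- The *largest simplex* problem asks for a simplex of maximum volume inside the convex hull of given points in $\mathbb R^k$.

**Theorem 3.9** (Optimal bases for volume problems). *Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, there is no $\varepsilon\in(0,1/2)$ for which a randomized polynomial-time algorithm, with probability at least $2/3$, approximates*

1. *the maximum subdeterminant within a factor of $(e-\varepsilon)^k$;*
2. *$D$-optimal design with $k=d$ within a factor of $e-\varepsilon$; or*
3. *the largest simplex within a factor of $(\sqrt e-\varepsilon)^k$.*

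*Proof.* Fix $\delta>0$. By Lemma 2.1, we can choose $\sigma$ with $\varphi(\sigma)-\ln\sigma\le-1+\delta$. Apply Theorem 3.5 with this $\sigma$ and error $\delta$. In the Yes case, some $S$ has $\det(M_S)^2=1$. In the No case, with high probability, every $S$ satisfies

$$\det(M_S)^2\le\sigma^{-k}\det(I+\sigma M_SM_S^{\top})\le e^{-k(1-2\delta)}.$$

Taking $\delta$ small proves (1), with $L$ the Gram matrix of the family, and also proves (2).

For (3), take the vectors together with the origin as the given points. In the Yes case, there is a simplex of volume $1/k!$. Volume is a convex function of each vertex, so some largest simplex has all its vertices among the given points. Expanding the determinant shows that such a simplex has volume at most $\frac{k+1}{k!}\max_S|\det M_S|$. In the No case, this is at most $(k+1)e^{-k(1/2-\delta)}/k!$. The factor $k+1$ is negligible for large $k$. $\square$

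**Remark 3.10** (Partition constraints). The basis in Lemma 3.7 uses exactly one vector for each pair $(v,j)$. Theorems 3.5 and 3.9(1) therefore also apply when the vectors come in $k$ groups and we must choose one from each group. For subdeterminants, this matches the base $e$ in the value estimate of Nikolov and Singh (2016).

## 4 Conclusion and Future Directions

We determined the approximability of log-determinant maximization under a cardinality constraint. Both directions rest on the variational formula (1). In the algorithm, its variable $b$ becomes a multiplier in the smoothed surrogate. In the hardness proof, it scales the covariance that replaces a random column. The same analysis shows that the known exponential approximations for volume maximization have the best possible base.

Several questions remain. Both our algorithm and our reduction are randomized. It would be good to have a deterministic algorithm with ratio exactly $\gamma^\star$, and a hardness proof that assumes only $\mathrm P\ne\mathrm{NP}$. We also do not know whether $\gamma^\star$ is achievable under general matroid constraints, where the trimming step of Algorithm 1 is no longer cheap. Finally, the construction of Section 3.2 may give tight bounds for $D$-optimal design with $k>d$ and for other spectral design criteria.

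## Usage of Artificial Intelligence

The results, proofs, and text of this paper were produced by a large language model. The proofs have not been formally verified.

# Appendix

## A Omitted Material from Section 2

*Proof of Lemma 2.1.* The expression in (1) is convex in $\ln b$, and its derivative vanishes exactly when $\lambda b^2+b=1$. We may therefore parametrize $\lambda>0$ by $b\in(0,1)$:

$$\lambda=\frac{1-b}{b^2},\qquad\varphi(\lambda)=b-1-2\ln b,\qquad1+\lambda=\frac{1-b+b^2}{b^2}.$$

Hence $\varphi(\lambda)-\ln\lambda=b-1-\ln(1-b)$, which tends to $-1$ as $b\to0$.

The ratio $\varphi(\lambda)/\ln(1+\lambda)$ is continuous and tends to $1$ at both ends of the range. At $b=0.31$, it equals $0.78620\ldots$. Thus the minimum is attained, and $\gamma^\star<0.7863$.

For the lower bound, let $c:=0.786$ and

$$g(b):=\varphi(\lambda)-c\ln(1+\lambda)=b-1-2(1-c)\ln b-c\ln(1-b+b^2).$$

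Differentiating gives

$$b(1-b+b^2)\,g'(b)=(b-1)^3-cb+2c-1.$$

The right-hand side is concave on $[0,1]$. It is negative at $0$, $0.31$, and $1$, and positive at $0.311$. So $g$ first decreases, then increases, and finally decreases to $g(1)=0$. Its only local minimum in $(0,1)$ lies in $(0.31,0.311)$. We have $g(0.31)>0.0004$, and $g'>-0.001$ on this interval. Hence $g>0$ on $(0,1)$, and so $\gamma^\star>0.786$. $\square$

*Proof of Proposition 2.2.* Feige et al. (2002) prove that, for some constant $\psi>0$, it is NP-hard to distinguish $5$-regular graphs that are $3$-colorable from those in which every $3$-coloring leaves at least a $\psi$ fraction of the edges monochromatic.

Take two copies of such a graph, and view each edge as the constraint that its endpoints receive different colors. Join the two copies of each vertex by three constraints that are always satisfied. Every vertex now lies in exactly $8$ constraints, and every constraint has two distinct endpoints.

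Let $V$ be the set of constraints, each labeled by its satisfying pairs of colors. Let $U$ be the set of vertices, each labeled by the three colors. Connect each constraint to its two endpoints, using the coordinate projections as the maps. This gives a simple Label Cover instance with degrees $2$ and $8$ and at most $9$ labels per vertex. It is satisfiable in the Yes case. In the No case, every labeling violates a constant fraction of its edges.

The parallel repetition theorem (Raz, 1998) states that, for label sets of constant size, the $t$-fold product of an instance whose value is bounded away from $1$ has value at most $2^{-\kappa t}$, for a constant $\kappa>0$. The product instance has the required degrees and label sets. $\square$

## B Solving the Concave Program (Lemma 3.3)

*Proof of Lemma 3.3.* Let $\omega:=\varepsilon/5$ and $\Lambda:=\max_i\ln(1+K_{ii})$. Then $0<\Lambda\le\mathrm{OPT}$, and both $\Lambda$ and $\ln(1/\Lambda)$ are at most polynomial in the input length.

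*Evaluating $\Psi$.* Fix $x\in[0,1]^n$, and write $y_i=x_ib_i$. By (2), $G(x,b)$ is convex in $(\ln b_i)_i$, and

$$\frac{\partial G}{\partial\ln b_i}=p_i(y)+y_i-x_i.\tag{4}$$

The Hessian is the covariance matrix of $\mathrm{DPP}(y)$ plus $\operatorname{diag}(y)$, so its norm is $O(n)$ whenever $b\le2$.

Coordinates with $x_i=0$ do not affect $G$. In the other coordinates, $G$ is coercive in $\ln b$, so a minimizer exists. We have $0\le p_i(y)\le y_iK_{ii}$, because $\det K_J\le K_{ii}\det K_{J\setminus\{i\}}$ for $i\in J$. By (4), some minimizer therefore satisfies $1/(1+K_{ii})\le b_i\le1$ for all $i$.

The ellipsoid method (Grötschel et al., 1988) minimizes $G(x,\cdot)$ over this box to additive error $\zeta$, in time polynomial in the input length and $\ln(1/\zeta)$. This gives an evaluation oracle for $\Psi$. By the bound on the Hessian, it also gives a point $b$ in the box at which the gradient (4) is as small as we wish.

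*Maximizing $\Psi$.* Using this oracle, we maximize the concave function $\Psi$ over $\{x\in[0,1]^n:\sum_ix_i\le k\}$ to additive error $\omega\Lambda$. By Lemma 3.2, the resulting point $x'$ satisfies $\Psi(x')\ge(\gamma^\star-\omega)\mathrm{OPT}$. Let

$$\hat x:=(1-\omega)x'+\frac\omega{2n}\mathbf 1.$$

Then $0<\hat x_i\le1-\omega/2$ for all $i$, and $\sum_i\hat x_i\le k-\omega/2$. Since $\Psi$ is concave and nonnegative,

$$\Psi(\hat x)\ge(1-\omega)\Psi(x')\ge(\gamma^\star-2\omega)\mathrm{OPT}.$$

*Choosing $y$.* Compute a rational point $\hat b$ in the box at which the gradient (4) of $G(\hat x,\cdot)$ has $\ell_1$-norm at most $\omega/2$. Set $y_i:=\hat x_i\hat b_i$ and $x:=p(y)+y$. By (4), $\|x-\hat x\|_1\le\omega/2$. Hence $x\in[0,1]^n$ and $\sum_ix_i\le k$.

For this fixed $y$, the function

$$z\mapsto G(z,y/z)=\ln\det(I+YK)+\sum_i\Big(z_i\ln\frac{z_i}{y_i}+y_i-z_i\Big)$$

is convex. Its partial derivatives at $\hat x$ are $\ln(1/\hat b_i)\in[0,\Lambda]$. Therefore,

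$$G(x,y/x)\ \ge\ G(\hat x,\hat b)-\frac\omega2\Lambda\ \ge\ \Psi(\hat x)-\frac\omega2\mathrm{OPT}\ \ge\ \Big(\gamma^\star-\frac\varepsilon2\Big)\mathrm{OPT}.\qquad\square$$
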